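# Parabolic induction of $p$-adic Banach representations: a classification theorem and Schneider's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive $p$-adic group. We classify the irreducible admissible unitary $p$-adic Banach representations of $G$ in terms of supercuspidal representations of Levi subgroups, and we determine the Jordan–Hölder series of the parabolic induction of any such irreducible representation. We also give a necessary and sufficient condition for the irreducibility of an arbitrary, not necessarily unitary, Banach principal series. This proves Schneider's conjecture of 2006 and answers a question of Abe and Herzig. Along the way we remove the restriction on $p$ from the Orlik–Strauch irreducibility theorem.

## 1. Results

Orlik and Strauch [OS] took up a question of Schneider and Teitelbaum: which parabolically induced $p$-adic representations are irreducible, and what are the Jordan–Hölder series of the others? They treated locally analytic representations induced from locally algebraic ones. We treat Banach representations, the basic objects of the $p$-adic Langlands program.

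**Notation.** Let $F/\mathbb Q_p$ be finite and let $G$ be the group of $F$-points of a connected reductive group. The coefficient field $E/\mathbb Q_p$ is finite, with integers $O$, uniformizer $\varpi$ and residue field $k$.

Fix a maximal split torus $T$ with centralizer $Z$, and a minimal parabolic subgroup $B=ZU$. Let $\Phi\supset\Phi^+\supset\Delta$ be the roots, positive roots and simple roots, and $\mathcal W$ the Weyl group. For $I\subset\Delta$, let $P_I=M_IN_I$ be the standard parabolic subgroup, and let $M'_I$ be generated by the root groups of $M_I$. Bars denote opposite subgroups.

We write $\operatorname{Ind}_I^J$ for unnormalized continuous induction from $P_I\cap M_J$ to $M_J$, using functions with $f(qg)=qf(g)$. Put $\operatorname{Ind}_I=\operatorname{Ind}_I^\Delta$. Subrepresentations are closed, and "irreducible" means topologically irreducible. The category $\operatorname{Ban}(G)$ of admissible unitary Banach representations is abelian and artinian, and induction is exact.

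### 1.1 The classification

An irreducible $\sigma\in\operatorname{Ban}(M_S)$ is *supercuspidal* if it is not a subquotient of $\operatorname{Ind}_J^S\rho$ for any $J\subsetneq S$ and any irreducible $\rho\in\operatorname{Ban}(M_J)$. For irreducible $\sigma$ put
$$\Delta(\sigma)=\{\alpha\in\Delta : Z\cap M'_\alpha\text{ acts trivially on }\sigma\}.$$
We use two group-theoretic facts ([AHHV, II.7], [AHV, §2.4]).

- **(E1)** If $\Delta(\sigma)\cap S\neq\emptyset$, then for $J=S\setminus\Delta(\sigma)$ the restriction $\sigma|_{M_J}$ is irreducible and $\sigma$ embeds in $\operatorname{Ind}_J^S(\sigma|_{M_J})$. So $\sigma$ is not supercuspidal.
- **(E2)** If $\Delta(\sigma)\cap S=\emptyset$, then $\Delta(\sigma)$ is orthogonal to $S$. For $S\subset Q\subset S\cup\Delta(\sigma)$, the representation $\sigma$ extends uniquely to a representation $\sigma_Q$ of $M_Q$ that is trivial on $M'_{Q\setminus S}$.

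In the situation of (E2) we call $(S,\sigma,Q)$ a *triple*, and put
$$I(S,\sigma,Q)=\operatorname{Ind}_Q\sigma_Q\Big/\sum_{\beta\in\Delta(\sigma)\setminus Q}\operatorname{Ind}_{Q\cup\beta}\sigma_{Q\cup\beta}.$$
For $J\supset Q$, the same construction for $M_J$ is written $I_J(S,\sigma,Q)$.

**Theorem A.**

1. The map $(S,\sigma,Q)\mapsto I(S,\sigma,Q)$ is a bijection from isomorphism classes of triples with $\sigma$ supercuspidal to isomorphism classes of irreducible objects of $\operatorname{Ban}(G)$.
2. Let $\Pi\in\operatorname{Ban}(M_J)$ be irreducible, and write $\Pi=I_J(S,\sigma,Q)$ as in (1). Then $\operatorname{Ind}_J\Pi$ has length $2^{|\Delta(\sigma)\setminus J|}$. Its Jordan–Hölder factors are the $I(S,\sigma,Q\cup A)$ with $A\subset\Delta(\sigma)\setminus J$. Its subrepresentations correspond bijectively to the upward closed families of such subsets $A$.
3. An irreducible $X\in\operatorname{Ban}(G)$ is supercuspidal if and only if $\Delta(X)=\emptyset$ and its ordinary parts for all proper parabolic subgroups vanish.

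For example, let $\sigma$ be a supercuspidal representation of $\prod_i\mathrm{GL}_{n_i}(F)$. Its induction to $\mathrm{GL}_n(F)$ is irreducible unless two adjacent blocks have size one and act in the same way on $\sigma$.

**Previous results.** The mod $p$ analogue is due to Abe, Henniart, Herzig and Vignéras [AHHV, AHV], following Barthel–Livné, Herzig and Abe. For Banach representations, Abe and Herzig [AH, Theorem 1.1] proved the irreducibility criterion contained in (2) for *finite-dimensional* absolutely irreducible $\Pi$. They assumed the hypothesis of [OS]:

$(*)$ $p>2$ if the absolute root system has a component of type $B$, $C$ or $F_4$, and $p>3$ if it has one of type $G_2$.

For general $\Pi$, as far as I know, even the finite length of $\operatorname{Ind}_J\Pi$ was open. Theorem A does not follow simply by reducing modulo $\varpi$. The reduction of an irreducible $\Pi$ is not known to have finite length. Moreover, already for $\mathrm{GL}_2(\mathbb Q_p)$, the reduction of a supercuspidal representation can consist of principal series.

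### 1.2 Schneider's conjecture

**Theorem B.** Let $\sigma$ be an absolutely irreducible finite-dimensional continuous representation of $M_I$, not necessarily unitary. Then $\operatorname{Ind}_I\sigma$ is reducible if and only if $\operatorname{Ind}_I^{I\cup\alpha}\sigma$ has a nonzero finite-dimensional subrepresentation for some $\alpha\in\Delta\setminus I$.

In particular, suppose that $G$ is split and $E$ contains all conjugates of $F$. For a continuous character $\chi$ of $T$, the representation $\operatorname{Ind}_B^G\chi$ is reducible if and only if, for some **simple** root $\alpha$,
$$\chi(\alpha^\vee(t))=\prod_{\iota:F\to E}\iota(t)^{a_\iota}\quad(t\in F^\times),\qquad\text{with all }a_\iota\in\mathbb Z_{\le0}.\tag{1.1}$$

Schneider [S, Conjecture 2.5] considered split simply connected semisimple $G$. Let $\rho$ be the half-sum of the positive roots. With the correction for $F\neq\mathbb Q_p$ given in [AH, §1.2], his conjecture says: if $\operatorname{Ind}_B^G\chi$ is reducible, then $t\cdot(\chi\rho^{-1})(\alpha^\vee(t))$ has the form (1.1) for some positive root $\alpha$. Theorem B implies this, because $\langle\rho,\alpha^\vee\rangle=1$ for simple $\alpha$. It also answers affirmatively the question in [AH, §1.2] whether reducibility is always detected by a simple root.

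**Previous results.** The sharp criterion was known for $\mathrm{GL}_2(\mathbb Q_p)$ [S] and for $\mathrm{GL}_n(F)$ with $n\le3$ [AH3]. Under $(*)$, it was known for unitary $\sigma$, more generally for $\sigma$ in a certain cone, and for most cases of rank one [AH]. Ban and Hundley [BH] proved irreducibility in an open cone. For $\mathrm{GL}_n$ and other split groups, [AH, Theorems 1.2 and 1.3] give sufficient conditions for irreducibility that are not sharp.

The proof of Theorem B uses the following result, stated precisely in §5.

**Theorem C.** The Orlik–Strauch irreducibility theorem holds for every $G$ and every $p$.

It was known under $(*)$ by [OS] and [AH, Appendix]. For all $p$, Ardakov and Schmidt [AS] proved it for the modules attached to certain smooth Schubert varieties.

**Method.** For Theorem A (§§2–4), we show that an ordinary parts functor, chosen according to the mod $p$ constituents, is exact on the reductions of a given subquotient of an induced representation. For Theorem B (§§5–7), we restrict to small subgroups $H_n$. A Banach representation of dimension $d$ has room for only $O(p^{nd})$ locally analytic pieces of dimension $d$. An Orlik–Strauch constituent with an infinite-dimensional smooth part contributes more than that.

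We do not classify the supercuspidal representations themselves.

## 2. Ordinary parts

A *torsion representation* is a smooth representation on an $O/\varpi^n$-module for some $n$. The admissible ones are artinian and closed under subquotients. Each therefore has a *transfinite composition series*: an exhaustive, well-ordered, increasing filtration, continuous at limit ordinals, with irreducible successive quotients. For a $G$-stable open bounded lattice $X^0$ in $X\in\operatorname{Ban}(G)$, put $X_n=X^0/\varpi^n$.

For a unipotent $p$-adic group $N$ and a torsion representation $V$ of $N$, put
$$H^i_c(N,V)=\varinjlim_{N_0}H^i(N_0,V).$$
The limit runs over increasing compact open subgroups, with corestriction as transition map. These functors commute with filtered colimits.

We use the following known results.

**(O1)** [Em] The functor $\operatorname{Ind}_J$ has a right adjoint $\operatorname{Ord}_J$, Emerton's ordinary parts for $\bar P_J$. This holds on admissible torsion representations and on $\operatorname{Ban}$. We have
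$$\operatorname{Ord}_JV=H^0_c(\bar N_J,V),\qquad \operatorname{Ord}_JX=\big(\varprojlim\nolimits_n\operatorname{Ord}_JX_n\big)[1/p].$$
The first formula restates the description of $\operatorname{Ord}_JV$ as the localization of $V^{N_0}$ at the Hecke operator $\operatorname{cores}\circ z$, for a central $z\in M_J$ strictly contracting $\bar N_J$ [Em, II, §§3.2–3.4].

**(O2)** [AHV, Theorem 1.2 and §5] There is a natural isomorphism $\operatorname{Ord}_J\operatorname{Ind}_I\cong\operatorname{Ind}_{I\cap J}^J\operatorname{Ord}_{I\cap J}$ on admissible torsion representations, and hence on $\operatorname{Ban}$.

**(O3)** ([AHHV], [AHV]; over finite fields, [HV]) Parts (1) and (2) of Theorem A hold for admissible smooth representations over $k$. For $\sigma$ supercuspidal over $k$, the representation $\operatorname{Ord}_JI(S,\sigma,Q)$ is $I_J(S,\sigma,Q)$ if $J\supset Q$, and is zero otherwise.

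**(O4)** ([GK], [Ly], [AHHV, II.8]) The module
$$\mathrm{St}_Q=C^\infty(P_Q\backslash G,O)\Big/\sum_{Q'\supsetneq Q}C^\infty(P_{Q'}\backslash G,O)$$
is free over $O$ and contains $C_c^\infty(\bar N_Q,O)$. Its reduction $\mathrm{St}_Q\otimes k=I(\emptyset,1,Q)$ is irreducible under $M'_\Delta$.

Say that $\operatorname{Ord}_J$ is *exact on $X^0$* if, for every $n$, it preserves short exact sequences of subquotients of $X_n$.

**Lemma 2.1.** If $\operatorname{Ord}_J$ is exact on $X^0$ and is nonzero on some subquotient of $X_1$, then $\operatorname{Ord}_JX\neq0$.

*Proof.* We have $\operatorname{Ord}_JX_1\neq0$, and the maps $\operatorname{Ord}_JX_{n+1}\to\operatorname{Ord}_JX_n$ are onto. So the inverse limit is nonzero. It is torsion free by left exactness. ∎

**Lemma 2.2.** Let $\tau$ be an admissible torsion representation of $M_J$.

(a) For every quotient $Y$ of $\operatorname{Ind}_J\tau$, the adjoint map $\tau\to\operatorname{Ord}_JY$ is onto.

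(b) The functor $\operatorname{Ord}_J$ is exact on subquotients of $\operatorname{Ind}_J\tau$.

(c) Assertion (a) also holds for $\tau\in\operatorname{Ban}(M_J)$.

*Proof.* (a) Suppose that $\tau$ is irreducible. By (O3), exactly one constituent of $\operatorname{Ind}_J\tau$ has nonzero $\operatorname{Ord}_J$, and its $\operatorname{Ord}_J$ is irreducible. Thus $\operatorname{Ord}_JY$ has length at most one. The adjoint map is nonzero if $Y\neq0$, so it is onto.

In general, take a transfinite composition series $(\tau_i)$, and let $Y_i\subset Y$ be the image of $\operatorname{Ind}_J\tau_i$. We show by induction that $\tau_i\to\operatorname{Ord}_JY_i$ is onto. The successor step follows from left exactness and the irreducible case, applied to $Y_{i+1}/Y_i$. The limit step holds because both functors commute with increasing unions.

(b) Let $A\subset A'\subset V=\operatorname{Ind}_J\tau$. By (a), an element of $\operatorname{Ord}_J(A'/A)\subset\operatorname{Ord}_J(V/A)$ lifts to $\operatorname{Ord}_JV$. The lift dies in $\operatorname{Ord}_J(V/A')$, so it lies in $\operatorname{Ord}_JA'$. Hence $\operatorname{Ord}_J(A'/A)=\operatorname{Ord}_JA'/\operatorname{Ord}_JA$.

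(c) Let $Y^0$ be the image of $\operatorname{Ind}_J\tau^0$. The surjections $\tau_n\to\operatorname{Ord}_JY_n$ have artinian kernels. By the Mittag-Leffler condition, their limit is onto. ∎

## 3. A vanishing theorem

We compute with Bruhat cells, following the method of Emerton [Em] and Hauseux [Ha]. In the next lemma, groups are unipotent, subgroups are algebraic, and dimensions are taken over $\mathbb Q_p$.

**Lemma 3.1.**

(a) If a normal subgroup $N'\subset N$ acts trivially on $V$, then $H^i_c(N,V)=0$ for $i<\dim N'$.

(b) Let $N,H\subset\bar U$ with $N$ normal, and let $\rho$ be a torsion representation of $H$. If $H^1_c(H\cap N,\rho)=0$, then $H^1_c(N,\text{c-Ind}_H^{\bar U}\rho)=0$.

*Proof.* Exhaust $N$ by an increasing sequence of compact open subgroups $N_j$. Restriction to open subgroups preserves injectives, so the $H^i_c$ are the derived functors of $H^0_c$.

(a) Let $A\subset N$ be normal, and put $A_l=A\cap N_l$. Then
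$$H^0_c(N/A,H^0_c(A,V))=\varinjlim\nolimits_{j\le l}V^{N_jA_l}=H^0_c(N,V).$$
If $V$ is injective, then $V^{A_l}$ is injective for $N_j/A_j$ when $l\ge j$. So $H^0_c(A,V)$ is acyclic, and there is a spectral sequence
$$H^a_c(N/A,H^b_c(A,V))\Rightarrow H^{a+b}_c(N,V).$$
If $N'\neq1$, choose $A\cong\mathbb Q_p$ inside $N'$ and central in $N$. Then $H^0_c(A,V)=0$, because the corestrictions are multiplications by powers of $p$. Also $N'/A$ acts trivially on each $H^b_c(A,V)$. Induction on $\dim N'$ finishes the proof.

(b) Put $H'=H\cap N$. The representation $\text{c-Ind}_{H'}^N\rho$ is the union of the $\operatorname{Ind}_{H'\cap N_j}^{N_j}\rho$. Shapiro's lemma gives
$$H^i_c(N,\text{c-Ind}_{H'}^N\rho)=H^i_c(H',\rho).$$
Indeed, the transition maps agree in degree zero by inspection, and hence in all degrees.

Now $V=\text{c-Ind}_H^{\bar U}\rho$ is the space of compactly supported sections of a sheaf of $N$-representations on the locally profinite space $HN\backslash\bar U$. Its stalks are conjugates of $\text{c-Ind}_{H'}^N\rho$. Since $H^1_c$ commutes with filtered colimits, any class in $H^1_c(N,V)$ has compact support and vanishes near each point. A finite partition of the support into compact open sets shows that the class is zero. ∎

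Connectedness below refers to the Dynkin diagram. We write $C^\perp$ for the set of simple roots orthogonal to $C$.

**Lemma 3.2.** Let $S\subset Q\subset\Delta$ with $S$ orthogonal to $Q\setminus S$. Let $\alpha\in Q\setminus S$, and let $C'$ be the connected component of $\alpha$ in $Q$. Let $C\subset\Delta$ be connected and contain $\alpha$, and assume that $C'$ is not a proper subset of $C$. Put $R=C\cup C^\perp$. Then for every $w\in\mathcal W$, the set
$$\Psi_w=w(\Phi^-\setminus\Phi_R)\cap(\Phi^+\cup\Phi_Q)$$
is either empty or contains at least two roots outside $\Phi_S$.

*Proof.* The assertion depends only on $\mathcal W_Qw\mathcal W_R$, so let $w$ have minimal length in this double coset. Every $\gamma>0$ with $w^{-1}\gamma<0$ then lies in $\Psi_w\setminus\Phi_Q$. This settles the case $\ell(w)\ge2$. There remain $w=1$ and $w=s_\beta$ with $\beta\in\Delta\setminus(Q\cup R)$. In the second case $\beta$ is one of the two required roots.

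Suppose $C'=C$. Then $Q\subset R$, so $\Psi_1=\emptyset$. If $w=s_\beta$, then $\beta$ is adjacent to some $\gamma\in C$. The negative root $s_\beta(-\gamma)$ involves $\beta$, so $-\gamma\in\Psi_w$.

Suppose $C'\not\subset C$. There are adjacent roots $\gamma\in C'\cap C$ and $\delta\in C'\setminus C$, and then $\delta\notin R$. So $\Psi_1$ contains $-\delta$ and $-\gamma-\delta$, and $\Psi_{s_\beta}$ contains $-\delta$.

All these negative roots lie in $\Phi_{C'}$, which is disjoint from $\Phi_S$. ∎

**Proposition 3.3.** Let $\pi=I(S,\sigma,Q)$ with $\sigma$ supercuspidal over $k$, and let $R$ be as in Lemma 3.2. Then $H^1_c(\bar N_R,\pi)=0$.

*Proof.* We first show, as in [GK] and [Ly], that $\pi|_{\bar U}$ has a finite filtration with quotients of the form
$$\text{c-Ind}_{\bar U\cap w^{-1}P_Qw}^{\bar U}\,\sigma_Q^w.\tag{3.1}$$
List $\mathcal W$ as $w_1,w_2,\dots$ by increasing length. The sets $\Omega_i=\bigcup_{j\le i}Bw_j\bar U$ are open. For $S\subset J\subset S\cup\Delta(\sigma)$, filter $V_J=\operatorname{Ind}_J\sigma_J$ by the subspaces $\mathrm{Fil}_iV_J$ of functions supported in $\Omega_i$. Put
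$$J_i=\{\beta\in S\cup\Delta(\sigma):w_i^{-1}\beta<0\}.$$
Then $J\subset J_i$ if and only if $w_i$ is the longest element of $\mathcal W_Jw_i$.

Supports are left $P_J$-stable, and the largest $P_J$-stable subset of $\Omega_i$ is the open set $\bigcup_{j\le i,\,J\subset J_j}P_Jw_j\bar U$. Hence $\mathrm{gr}_iV_J=0$ unless $J\subset J_i$. If $J\subset J_i$, restriction to $w_i\bar U$ identifies $\mathrm{gr}_iV_J$ with the compact induction of $\sigma_J^{w_i}$ from
$$\bar U\cap w_i^{-1}P_Jw_i=\bar U\cap w_i^{-1}Uw_i.$$
In particular $\mathrm{gr}_iV_{J_i}\to\mathrm{gr}_iV_J$ is an isomorphism.

For each $i$ with $J_i\supset S$, choose a subspace $E_i\subset\mathrm{Fil}_iV_{J_i}$ that maps isomorphically onto $\mathrm{gr}_iV_{J_i}$. Then $V_J=\bigoplus_{J_i\supset J}E_i$ for every $J$, so $\pi=\bigoplus_{J_i=Q}E_i$. The filtration induced on $\pi$ therefore has the quotients $\mathrm{gr}_iV_Q$ with $J_i=Q$. These have the form (3.1).

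By Lemma 3.1(b), it remains to show that $H^1_c(H,\sigma_Q^w)=0$ for $H=\bar N_R\cap w^{-1}P_Qw$. The roots of $wHw^{-1}$ form the set $\Psi_w$. If it is empty, then $H=1$. Otherwise the root spaces for $\Psi_w\setminus\Phi_S$ span an ideal of the Lie algebra, of dimension at least two by Lemma 3.2. The corresponding normal subgroup is generated by elements of $N_Q$ and of $M'_{Q\setminus S}$, so it acts trivially on $\sigma_Q$. Apply Lemma 3.1(a). ∎

## 4. Proof of Theorem A

**Proposition 4.1.** Let $\alpha\in\Delta$ and $J=\Delta\setminus\alpha$. Let $X$ be a nonzero subquotient of $\operatorname{Ind}_J\Pi$, where $\Pi\in\operatorname{Ban}(M_J)$ is arbitrary. Then either $\operatorname{Ord}_RX\neq0$ for some $R\subsetneq\Delta$, or $M'_\alpha$ acts trivially on $X$.

*Proof.* Give $X$ the lattice induced by $\operatorname{Ind}_J\Pi^0$. Then $X_n$ is a subquotient of $\operatorname{Ind}_J\Pi_n$, so $\operatorname{Ord}_J$ is exact on $X^0$ by Lemma 2.2. We may assume $\operatorname{Ord}_JX=0$. By Lemma 2.1, $\operatorname{Ord}_J\pi=0$ for every irreducible subquotient $\pi=I(S,\sigma,Q)$ of $X_1$. By (O3), this means $\alpha\in Q$.

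A transfinite composition series of $\Pi_1$ shows that $\pi$ is a constituent of $\operatorname{Ind}_J\tau$ for some irreducible $\tau$. So $S\subset J$, and $\alpha\in Q\setminus S$. Let $C(\pi)$ be the connected component of $\alpha$ in $Q$.

Choose $C=C(\pi_0)$ minimal among the sets $C(\pi)$, and put $R=C\cup C^\perp$. Proposition 3.3 gives $H^1_c(\bar N_R,\pi)=0$ for every $\pi$. By transfinite induction, $H^1_c(\bar N_R,-)$ vanishes on every subquotient of every $X_n$. Hence $\operatorname{Ord}_R$ is exact on $X^0$. The set $Q$ attached to $\pi_0$ lies in $R$, so $\operatorname{Ord}_R\pi_0\neq0$. Lemma 2.1 gives $\operatorname{Ord}_RX\neq0$, which proves the proposition if $R\neq\Delta$.

If $R=\Delta$, then $C$ is a connected component of $\Delta$, and minimality forces $C(\pi)=C$ for every $\pi$. The normal subgroup $M'_C$ of $G$ then acts trivially on every $\pi$. It is a perfect group, so $X_n/X_n^{M'_C}$ has no nonzero $M'_C$-invariants. This quotient therefore has no irreducible subrepresentation, and so it is zero. Thus $M'_C$ acts trivially on $X$. ∎

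Call an irreducible $\sigma\in\operatorname{Ban}(M_S)$ *cuspidal* if $\Delta(\sigma)\cap S=\emptyset$ and $\operatorname{Ord}_J\sigma=0$ for all $J\subsetneq S$. Supercuspidal representations are cuspidal. This follows from (E1) and adjunction, since a nonzero $\operatorname{Ord}_J\sigma$ has an irreducible subrepresentation.

Fix a triple with $\sigma$ cuspidal. Put $D=\Delta(\sigma)$ and $V=I(S,\sigma,Q)$. By exactness of induction,
$$V=\operatorname{Ind}_{S\cup D}I_{S\cup D}(S,\sigma,Q),$$
and $V$ is a quotient of $\operatorname{Ind}_JI_J(S,\sigma,Q)$ for every $J\supset Q$. If $\Delta=S\cup D$, the image $V^0$ of $\operatorname{Ind}_Q\sigma_Q^0$ satisfies
$$V_n=(\sigma_\Delta)_n\otimes_O\mathrm{St}_Q,\tag{4.1}$$
because the presentation of $\mathrm{St}_Q$ in (O4) splits over $O$. In particular $V\neq0$ in all cases.

**Lemma 4.2.** If $J\supset Q$, then $\operatorname{Ord}_JV$ is a nonzero quotient of $I_J(S,\sigma,Q)$. Otherwise $\operatorname{Ord}_JV=0$.

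*Proof.* The first assertion follows from adjunction and Lemma 2.2(c). For the second, transitivity of adjoints reduces us to $J=\Delta\setminus\beta$ with $\beta\in Q$. By (O2) we may assume $\Delta=S\cup D$, so that (4.1) applies.

If $\beta\in D$, then $\bar N_J\subset M'_D$ acts trivially on $\sigma_\Delta$. So $V_n|_{\bar N_J}$ has a finite filtration by direct sums of copies of $\mathrm{St}_Q\otimes k$. On these, $H^0_c(\bar N_J,-)$ vanishes by (O3).

If $\beta\in S$, then $\bar N_J\subset M'_S$ acts trivially on the free module $\mathrm{St}_Q$. So $\varprojlim\operatorname{Ord}_JV_n$ embeds in a product of copies of $\varprojlim\operatorname{Ord}_{S\setminus\beta}\sigma_n=0$. ∎

**Proposition 4.3.** $V$ is irreducible.

*Proof.* We use induction on $|\Delta|$. If $Q=\Delta$, then $V=\sigma_\Delta$ is irreducible. Assume $Q\neq\Delta$, and let $0\neq X\subset V$. We claim that $\operatorname{Ord}_RX\neq0$ for some $R\neq\Delta$.

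*Case $\Delta=S\cup D$.* Take $\alpha\in D\setminus Q$, and put $R=\Delta\setminus\alpha$ and $X^0=X\cap V^0$. By Lemma 2.2, $\operatorname{Ord}_R$ is exact on $X^0$. By (4.1) and (O4), $V_1|_{M'_D}$ is a direct sum of copies of the irreducible representation $\mathrm{St}_Q\otimes k$. So $X_1|_{M'_D}$ contains a copy of it. Since $\bar N_R\subset M'_D$ and $R\supset Q$, we get $H^0_c(\bar N_R,X_1)\neq0$. Lemma 2.1 gives the claim.

*Case $\Delta\neq S\cup D$.* Take $\alpha\notin S\cup D$. If the claim fails, then $M'_\alpha$ acts trivially on $X$ by Proposition 4.1. The representation $\Pi=I_{S\cup D}(S,\sigma,Q)$ is irreducible by induction, so evaluation at $1$ maps $X$ onto a dense subspace of $\Pi$. Thus $Z\cap M'_\alpha$ acts trivially on $\Pi$. By (O4), $\Pi$ contains $\sigma\otimes C_c^\infty(\bar N_Q\cap M_{S\cup D},E)$, which maps $Z$-equivariantly onto $\sigma$ by evaluation at $1$. So $\alpha\in D$, a contradiction.

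Now take $R$ as in the claim. By Lemma 4.2, $R\supset Q$ and $\operatorname{Ord}_RV$ is a quotient of $I_R(S,\sigma,Q)$, which is irreducible by induction. Hence $\operatorname{Ord}_RX=\operatorname{Ord}_RV$. By adjunction, the surjection $\operatorname{Ind}_RI_R(S,\sigma,Q)\to V$ factors through $X$. So $X=V$. ∎

**End of the proof of Theorem A.** By Lemma 4.2, $Q$ is the smallest set with $\operatorname{Ord}_QV\neq0$, and $\operatorname{Ord}_QV=\sigma_Q$. We recover $S=Q\setminus\Delta(\sigma_Q)$ and $\sigma=\sigma_Q|_{M_S}$. So $V$ determines its triple among all triples with $\sigma$ cuspidal.

Form partial sums of the subrepresentations $\operatorname{Ind}_{Q'}\sigma_{Q'}\subset\operatorname{Ind}_Q\sigma_Q$, for $Q\subset Q'\subset S\cup D$, in order of decreasing $|Q'|$. The successive quotients are quotients of the irreducible representations $I(S,\sigma,Q')$. These are pairwise non-isomorphic, and each is a subquotient of $\operatorname{Ind}_Q\sigma_Q$. Hence they are exactly its Jordan–Hölder factors, each occurring once.

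By Lemma 4.2 and adjunction, the only irreducible quotient of $\operatorname{Ind}_Q\sigma_Q$ is $I(S,\sigma,Q)$. So $\operatorname{Ind}_Q\sigma_Q$ is the smallest subrepresentation of $\operatorname{Ind}_S\sigma$ having this constituent. The subrepresentations of $\operatorname{Ind}_S\sigma$ therefore correspond to the upward closed families of sets $Q$.

By transitivity and exactness of induction, every irreducible object of $\operatorname{Ban}(G)$ is a subquotient of some $\operatorname{Ind}_S\sigma$ with $\sigma$ supercuspidal. This proves (1).

Part (2) follows because $\operatorname{Ind}_JI_J(S,\sigma,Q)$ is the quotient of $\operatorname{Ind}_Q\sigma_Q$ by the sum of the $\operatorname{Ind}_{Q\cup\beta}\sigma_{Q\cup\beta}$ with $\beta\in(D\cap J)\setminus Q$.

Finally, a cuspidal $X$ equals $I(\Delta,X,\Delta)$. By uniqueness, $(\Delta,X,\Delta)$ is the triple given by (1), so $X$ is supercuspidal. This proves (3). ∎

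## 5. The Orlik–Strauch theorem for all $p$

By Weil restriction we now take $F=\mathbb Q_p$. We assume that $G$ splits over $E$. Lie algebras are tensored with $E$, and a prime on a representation denotes its continuous dual. Highest weights refer to a Cartan subalgebra $\mathfrak t_0\subset\operatorname{Lie}Z$ and a Borel subalgebra containing $\mathfrak t_0+\mathfrak u$.

Let $\mathcal O^{P_I}$ be the category of modules in the parabolic category $\mathcal O^{\mathfrak p_I}$ with a compatible, locally finite, locally analytic action of $P_I$. Write $L\in\mathcal O^{P_I}$ as $(U(\mathfrak g)\otimes_{U(\mathfrak p_I)}W)/\mathfrak d$, with $W$ finite-dimensional and $P_I$-stable. For an admissible smooth representation $\pi$ of $M_I$, the representation $\mathcal F_I(L,\pi)$ is the subspace of $(\operatorname{Ind}_{P_I}^GW'\otimes\pi)^{\rm an}$ cut out by the differential equations $\mathfrak d$. It is admissible. Put $\mathcal F_I(L)=\mathcal F_I(L,1)$. The module $L$ maps to $\mathcal F_I(L)'$, as functionals supported at the base point.

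Call $L\in\mathcal O^{P_J}$ *$J$-maximal* if it is a simple highest weight $\mathfrak g$-module and is not locally $\mathfrak p_{J'}$-finite for any $J'\supsetneq J$. Theorem C is the following statement:

> If $L$ is $J$-maximal and $\pi$ is irreducible, then $\mathcal F_J(L,\pi)$ is irreducible.

This covers the locally $F$-analytic representations of [OS]. They are the case in which $\mathfrak g$ acts through the factor belonging to one embedding of the original field $F$.

We use the following formal properties; see [OS, §§3, 4, 8] and, in general, [AH, §§1.3, 1.7 and Appendix]. They do not involve $(*)$, which enters only through the irreducibility theorem.

- **(F1)** $\mathcal F_I$ is exact in both variables, and $\mathcal F_I(U(\mathfrak g)\otimes_{U(\mathfrak p_I)}W,\pi)=(\operatorname{Ind}_{P_I}^GW'\otimes\pi)^{\rm an}$.
- **(F2)** If $L\in\mathcal O^{P_J}$ with $J\supset I$, then $\mathcal F_I(L,\pi)=\mathcal F_J(L,(\operatorname{Ind}_I^J\pi)^{\rm sm})$, by induction in stages.
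- **(F3)** Suppose that $G^{\rm der}$ is simply connected. After a finite extension of $E$, an absolutely simple object of $\mathcal O^{P_I}$ has the form $L\otimes\tau'$, with $L$ being $J$-maximal for some $J\supset I$ and $\tau$ smooth and finite-dimensional. Equivalently, an absolutely irreducible finite-dimensional representation of $M_I$ has the form $\sigma_0\otimes\tau$ with $\sigma_0'=L^{\mathfrak n_I}$.
- **(F4)** The elements of $\mathfrak g$ acting locally finitely on a simple highest weight module form a parabolic subalgebra. Every root vector outside it acts injectively [OS, Corollaries 8.6 and 8.7].

Let $K$ be the maximal compact subgroup attached to a special point in the apartment of $T$, so that $G=BK$. The Bruhat–Tits model provides a $K$-stable lattice $\mathfrak g_0$ in the $\mathbb Q_p$-Lie algebra that is graded by the weights of $T$. Rescale it so that the groups $H_n=\exp(p^n\mathfrak g_0)$, $n\ge0$, are uniform open normal subgroups of $K$.

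Put $P=P_J$ and $K_n=H_n(K\cap P)$. For $L\in\mathcal O^P$, let $\mathcal E_n\subset\mathcal F_J(L)$ consist of the functions supported on $PH_n$. Let $\mathcal F^{(n)}\subset\mathcal F_J(L,\pi)$ consist of the functions with $f(K)\subset W'\otimes\pi^{H_n\cap P}$. A locally analytic function $K\to W'\otimes\pi$ takes values in a finite-dimensional subspace, and the equations $\mathfrak d$ are local. Therefore
$$\mathcal F_J(L,\pi)=\bigcup_n\mathcal F^{(n)},\qquad \mathcal F^{(n)}|_{H_n}=\bigoplus_{g\in K/K_n}g\big(\mathcal E_n\otimes\pi^{H_n\cap P}\big).\tag{5.1}$$

If $L$ is $J$-maximal, take $W=L^{\mathfrak n_J}$. Then $\mathfrak d$ is $P$-stable and lies in $\bar{\mathfrak n}_JU(\bar{\mathfrak n}_J)\otimes W$. Extension by zero from the big cell gives
$$C_c^\infty(\bar N_J,W'\otimes\pi)\subset\mathcal F_J(L,\pi).\tag{5.2}$$

**Proposition 5.1.** Let $L$ be $J$-maximal.

(a) Every highest weight vector in $\mathcal F_J(L)'$ lies in $L$.

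(b) For each $l$, the $H_l$-representations $g\mathcal E_l$, $g\in K/K_l$, are irreducible, pairwise non-isomorphic, and have only scalar endomorphisms.

(c) Every nonzero subrepresentation of $\mathcal F_J(L,\pi)$ contains $\mathcal F_J(L,\pi_*)$ for some nonzero subrepresentation $\pi_*\subset\pi$.

Part (c) proves Theorem C. Over a smaller coefficient field, extend scalars and sum the Galois conjugates of $\pi_*$.

The framework of the proof is that of [OS, §5]. Steps 2 and 3 replace the estimates there that required $(*)$.

*Proof.* **Step 1: completions.** Put $\kappa=1$ for odd $p$ and $\kappa=2$ for $p=2$. Fix $s\in p^{\mathbb Q}$ with $s>1/p$ and $s^\kappa<p^{-1/(p-1)}$. Let $A_n=D_s(H_n)$ be the Banach completion of the distribution algebra $D(H_n)$ defined in [ST]. By results of Schmidt (see [OS, proof of Theorem 5.5, Step 3]):

- $U(\mathfrak g)$ is dense in $A_n$, and the ordered monomials in a basis of $p^n\mathfrak g_0$ form an orthogonal basis;
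- the functors $\mathbf S\mapsto\mathbf S_n=A_n\otimes_{D(H_n)}\mathbf S$, for $n\ge l$, are exact on coadmissible $D(H_l)$-modules, and $\mathbf S=\varprojlim\mathbf S_n$.

Put $\mathbf M=\mathcal F_J(L)'$ and $\hat L_n=A_n\otimes_{D(H_n)}\mathcal E_n'$. Then
$$\mathbf M_n=\bigoplus_{g\in K/K_n}g\hat L_n.$$
The $A_n$-module $\hat L_n$ is generated by $W$. It is therefore a quotient of $A_n^-\otimes W$, where $A_n^-$ is the closure of $U(\bar{\mathfrak n}_J)$. By (5.2), $\hat L_n\neq0$ for large $n$. We consider only such $n$. The simple module $L$ then embeds densely in $\hat L_n$.

Let $z\in\operatorname{Lie}T$ be the derivative of a cocharacter defining $P$. It acts on $W$ by a scalar $c$. It acts diagonally on an orthogonal basis of $A_n^-\otimes W$, with eigenvalues in $c-\mathbb Z_{\ge0}$ and finite-dimensional eigenspaces.

Polynomials uniformly approximate characteristic functions of balls in $c+\mathbb Z_p$. So each eigenspace projector is a pointwise limit of polynomials in $z$. It follows that every vector of $\hat L_n$ is uniquely a convergent sum of $z$-eigenvectors in $L$, and that a closed $z$-stable subspace contains the components of its elements. Consequently:

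- $\hat L_n$ has no nonzero proper closed $\mathfrak g$-submodule, so it is a simple $A_n$-module;
- a root vector that is injective on $L$ is injective on $\hat L_n$.

**Step 2: separating points.** Let $q\in P$, and choose $a$ with $qH_{n+a}q^{-1}\subset H_n$ for all large $n$. The action of $q$ maps $\mathcal E_{n+a}'$ into $\mathcal E_n'$. It induces a continuous map
$$q:\hat L_{n+a}\to\hat L_n$$
that extends the action of $q$ on $L$ and intertwines $x\in\mathfrak g$ with $\operatorname{Ad}(q)x$. Its kernel is a proper closed $\mathfrak g$-submodule, so this map is injective.

Let $\Sigma_n$ be the set of $g\in K$ such that $g\hat L_n$ has a nonzero vector killed by $\mathfrak u$. It is a union of cosets of $K_n$, hence compact, and it contains $1$. Taking $q=1$ above shows that $\Sigma_{n+1}\subset\Sigma_n$. We claim that
$$\text{for every }l,\qquad\Sigma_n\subset K_l\ \text{ for all large }n.\tag{5.3}$$
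By compactness, it suffices to show that each $g\in K\setminus P$ lies outside some $\Sigma_n$.

Write $g=uwq$ with $u\in U$, $q\in P$ and $w\notin\mathcal W_J$. The algebras $\mathfrak p_J$ and $\operatorname{Ad}(w^{-1})\mathfrak u$ generate a subalgebra that is defined over $\mathbb Q_p$ and strictly contains $\mathfrak p_J$. It therefore equals $\mathfrak p_{J'}$ for some $J'\supsetneq J$. By maximality and (F4), $\operatorname{Ad}(w^{-1})\mathfrak u$ contains a root vector $y$ that is injective on $L$, and so on $\hat L_n$.

If $v\in\hat L_{n+a}$ and $\mathfrak u$ kills $gv$, then $y$ kills $qv\in\hat L_n$. Hence $v=0$. This proves (5.3).

**Step 3: proof of (a) and (b).** By (5.3), a highest weight vector $v\in\mathbf M$ lies in $\mathcal E_l'$ for every $l$. Its image in $\hat L_l$ is a $z$-eigenvector, so it lies in $L$. These images are compatible as $l$ varies. Hence $v\in L$, which proves (a).

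Let $\mathbf S\subset\mathbf M$ be a closed $D(H_l)$-submodule, and let $m\ge l$. If $g\hat L_n\cong g'\hat L_n$, then $g^{-1}g'\in\Sigma_n$. So, by (5.3), for large $n$ each isotypic component of the semisimple module $\mathbf M_n$ lies over a single coset of $K_m$. The projectors of the decomposition
$$\mathbf M=\bigoplus_{g\in K/K_m}g\mathcal E_m'$$
therefore preserve $\mathbf S_n$ for all large $n$. Hence they preserve $\mathbf S$, and so also $\mathbf S_m$.

Apply this with $m=l$ to the graph of a homomorphism. It shows that there are no nonzero maps between distinct summands $g\mathcal E_l'$.

Next let $0\neq\mathbf S\subset\mathcal E_l'$. For large $m$, the module $\mathbf S_m$ is a nonempty sum of some of the simple summands $g\hat L_m$, $g\in K_l/K_m$. The group $H_l$ permutes these transitively. So $\mathbf S_m$ contains all of them, and $\mathbf S=\mathcal E_l'$.

By (a), an endomorphism of $\mathcal E_l'$ preserves the highest weight line of $L$, which generates it. So the endomorphism is scalar. This proves (b).

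**Step 4: proof of (c).** Let $Y$ be a nonzero subrepresentation. By (b) and (5.1), $Y\cap\mathcal F^{(n)}$ is the sum of the $K$-translates of $\mathcal E_n\otimes\pi_n$, for some subspace $\pi_n\subset\pi^{H_n\cap P}$. Since $\mathcal E_{n+1}\subset\mathcal E_n$, the $\pi_n$ increase. Their union $\pi_*$ is nonzero.

For $q\in P$, we have $q(f\otimes v)=qf\otimes qv$ whenever $f$ is supported close enough to the base point. So $\pi_*$ is $P$-stable. Now (5.1), applied to $\pi_*$, shows that $\mathcal F_J(L,\pi_*)\subset Y$. ∎

## 6. Counting pieces of top dimension

Let $H$ be a uniform group of dimension $m$, and let $r\in p^{\mathbb Q}\cap(1/p,1)$. We use the following facts from [ST, §§4, 7, 8].

- $\operatorname{gr}D_r(H)=(\operatorname{gr}E)[X_1,\dots,X_m]$, and $D_r(H)$ is flat over $D(H)$.
- On admissible Banach representations, $X\mapsto X^{\rm an}$ is exact, $X^{\rm an}$ is dense in $X$, and $(X^{\rm an})'=D(H)\otimes_{O[[H]]}X'$.
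- An admissible locally analytic representation $V$ has a canonical dimension $d(V)$. It is unchanged by restriction to open subgroups, and the dimension of an extension is the maximum of the two dimensions. For $r$ close to $1$, the support of $\operatorname{gr}(D_r(H)\otimes V')$, taken for any good filtration, has codimension $m-d(V)$.

For an admissible Banach representation $X\neq0$, put $d(X)=d(X^{\rm an})$. Choose an $H$-stable lattice in $X$. Let $\mathbf N$ be its $O$-dual, and put $\bar{\mathbf N}=\mathbf N/\varpi$. Let $\mathfrak m$ be the maximal ideal of $k[[H]]$. Define $d$ and $e_H(X)>0$ by
$$\dim_k\bar{\mathbf N}/\mathfrak m^t\bar{\mathbf N}\sim e_H(X)\,t^d/d!\qquad(t\to\infty).$$

The graded comparison in the next proof appears in Sorgdrager [So]; see also Ding [Di, §2.3], who uses related multiplicity bounds to prove finite length in rank one.

**Lemma 6.1.** We have $d=d(X)$. Any finite filtration of $X^{\rm an}$ by closed $H$-stable subspaces has at most $e_H(X)$ successive quotients of dimension $d$. For a fixed $H_0$-stable lattice, $e_{H_n}(X)=O(p^{nd})$.

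*Proof.* Lift the first three terms of a graded free resolution of $\operatorname{gr}\bar{\mathbf N}$ to a filtered free resolution of $\bar{\mathbf N}$. Since $\mathbf N$ is $O$-flat, this lifts further to an exact sequence
$$F_2\to F_1\to F_0\to\mathbf N\to0$$
with the $F_i$ finite free over $O[[H]]$. In $D_r(H)\otimes F_i$, give a basis vector of degree $a$ the norm $r^{\kappa a}$.

Choose $r$ so close to $1$ that $|\varpi|<r^{\kappa b}$ for each of the finitely many degree differences $b$. Terms divisible by $\varpi$ then do not contribute to the graded maps. So $\operatorname{gr}(D_r(H)\otimes F_\bullet)$ is the original graded complex tensored with $\operatorname{gr}E$. It is exact in the middle, so $D_r(H)\otimes F_1\to D_r(H)\otimes F_0$ is strict. Therefore
$$\operatorname{gr}(D_r(H)\otimes\mathbf N)\cong\operatorname{gr}E\otimes_k\operatorname{gr}\bar{\mathbf N}.$$

This gives $d=d(X)$. The sum of the lengths of this module at the primes of codimension $m-d$ is at most $e_H(X)$. This sum is additive along the induced filtration. For $r$ close to $1$, each successive quotient of dimension $d$ contributes at least one. This proves the second assertion.

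Finally, let $\mathfrak m_n$ be the maximal ideal of $k[[H_n]]$, and let $(h_i)$ be an ordered basis of $H_0$. Then $(h_i-1)^{p^n}\in\mathfrak m_n$, so $\mathfrak m_0^{mp^n}\subset\mathfrak m_nk[[H_0]]$. Since $H_n$ is normal, $\mathfrak m_0^{mp^nt}\bar{\mathbf N}\subset\mathfrak m_n^t\bar{\mathbf N}$. Hence $e_{H_n}(X)\le(mp^n)^de_{H_0}(X)$. ∎

Put $d_J=\dim P_J\backslash G$. For large $n$, the number $|K/K_n|$ of $H_n$-orbits on $P_J\backslash G$ is a constant multiple of $p^{nd_J}$.

**Lemma 6.2.**

(a) Let $W$ be a finite-dimensional continuous representation of $P=P_J$. Every nonzero quotient of $\operatorname{Ind}_P^GW$ has dimension $d_J$. Moreover $e_{H_n}(\operatorname{Ind}_P^G1)=|K/K_n|$ for large $n$.

(b) For $L\in\mathcal O^P$ and $\pi\neq0$, we have $d(\mathcal F_J(L,\pi))=d(\mathcal F_J(L))\le d_J$.

For split groups, compare (b) with Schmidt–Strauch [SS].

*Proof.* (a) For large $n$, the group $H_n\cap P$ acts trivially modulo $\varpi$ on a $(K\cap P)$-stable lattice of $W$. The module $\bar{\mathbf N}$ for $\operatorname{Ind}_P^GW$ is then a direct sum of $|K/K_n|\dim W$ conjugates of $k[[H_n/(H_n\cap P)]]$. The graded module of each summand is a polynomial ring in $d_J$ variables. This gives the multiplicity.

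A nonzero quotient, with the quotient lattice, gives a nonzero submodule of $\bar{\mathbf N}$. For the induced filtration, its graded module is a nonzero submodule of a direct sum of such polynomial rings. So it has dimension $d_J$.

(b) The inequality follows from (a). By (5.1), $d(\mathcal F^{(n)})=d(\mathcal F_J(L))$ for large $n$. Averaging on $\pi$ makes the duals of the $\mathcal F^{(n)}$ an increasing chain of $K$-stable direct summands of $\mathcal F_J(L,\pi)'$, with dense union. After tensoring with the noetherian Banach algebra $D_r(H_0)$, the chain reaches the whole module. This gives the equality. ∎

**Proposition 6.3.** Let $X$ be an admissible Banach representation of $G$. Suppose that $X^{\rm an}$ has a nonzero subquotient $\mathcal F_J(L,\pi)$ of dimension $d=d(X)$. Then $d=d_J$ and $\pi$ is finite-dimensional.

*Proof.* The $H_n$-representations $g\mathcal E_n$ are conjugate, and their sum is $\mathcal F_J(L)$. By Lemma 6.2(b), each has dimension $d$. Now (5.1) and Lemma 6.1 give
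$$|K/K_n|\cdot\dim\pi^{H_n\cap P}\le e_{H_n}(X)=O(p^{nd}).$$
So $p^{n(d_J-d)}\dim\pi^{H_n\cap P}$ is bounded. Since $d\le d_J$, both assertions follow. ∎

## 7. Proof of Theorem B

If $\operatorname{Ind}_I^{I\cup\alpha}\sigma$ has a nonzero finite-dimensional subrepresentation, then inducing it gives a nonzero proper subrepresentation of $\operatorname{Ind}_I\sigma$. For the converse we begin with smooth inducing representations.

**Proposition 7.1.** Let $\tau$ be an irreducible finite-dimensional smooth representation of $M_I$. Suppose that $(\operatorname{Ind}_I^J\tau)^{\rm sm}$ has no nonzero finite-dimensional subrepresentation for any $J\supsetneq I$. Then $V=\operatorname{Ind}_I\tau$ is irreducible.

*Proof.* Let $L_1,\dots,L_t$ be the composition factors of $U(\mathfrak g)\otimes_{U(\mathfrak p_I)}E$, listed with multiplicity. Their weights are algebraic, so each $L_i$ is $J_i$-maximal for some $J_i\supset I$ (see [OS, Lemmas 2.8 and 3.2]). By (F1) and (F2), $V^{\rm an}$ has a filtration with quotients
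$$V_i=\mathcal F_I(L_i,\tau)=\mathcal F_{J_i}(L_i,\pi_i),\qquad\pi_i=(\operatorname{Ind}_I^{J_i}\tau)^{\rm sm}.$$

At most one $V_i$ has dimension $d_I$. Indeed, $d(V_i)=d(\mathcal F_I(L_i))$, and the $\mathcal F_I(L_i)$ are the quotients of a filtration of $(\operatorname{Ind}_I1)^{\rm an}$. On restriction to $H_n$, each of them splits into $|P_I\backslash G/H_n|$ conjugate summands. By Lemmas 6.1 and 6.2(a), there is room for only that many pieces of dimension $d_I$ in total.

Let $0\neq X\subset V$. The induced filtration of $X^{\rm an}$ has quotients $X_i\subset V_i$. Choose $i$ with $d(X_i)=d(X)$. By Proposition 5.1(c),
$$\mathcal F_{J_i}(L_i,\pi_*)\subset X_i\subset\mathcal F_{J_i}(L_i,\pi_i)$$
for some nonzero subrepresentation $\pi_*\subset\pi_i$. The two outer terms have the same dimension by Lemma 6.2(b), so both have dimension $d(X)$.

By Proposition 6.3, $\pi_*$ is finite-dimensional and $d(X)=d_{J_i}$. The hypothesis forces $J_i=I$. Then $\pi_*=\tau$, so $X_i=V_i$, and this is the unique quotient of dimension $d_I$.

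It follows that $(V/X)^{\rm an}$ is filtered by representations of dimension less than $d_I$. Lemma 6.2(a) gives $V/X=0$. ∎

The reduction to this case is [AH, Theorem 1.5] under $(*)$. We adapt its proof, which builds on socle computations of Orlik–Schraen and Breuil, so that it applies to all $p$.

Assume that no $\alpha$ satisfies the condition of Theorem B. This assumption is preserved by finite extensions of $E$, and irreducibility descends from them. So we may enlarge $E$. Replacing $G$ by a $z$-extension, which is a central extension surjective on rational points, we may assume that $G^{\rm der}$ is simply connected.

By (F3), write $\sigma=\sigma_0\otimes\tau$, where $\sigma_0'=L_0^{\mathfrak n_I}$ and $L_0$ is $J$-maximal of highest weight $\lambda$. Put $W=L_0^{\mathfrak n_J}$. This is a finite-dimensional representation of $M_J$, and there is a $P_I$-equivariant surjection $W'\to\sigma_0$.

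**Step 1: $\operatorname{Ind}_I^J\tau$ is irreducible.** Otherwise, Proposition 7.1 for $M_J$ gives a set $I\subsetneq J'\subset J$ and a nonzero finite-dimensional $\rho\subset(\operatorname{Ind}_I^{J'}\tau)^{\rm sm}$. The map $W'\otimes\rho\to\sigma_0\otimes\tau$ is nonzero and $(P_I\cap M_{J'})$-equivariant. For $\alpha\in J'\setminus I$, Frobenius reciprocity gives a nonzero map $W'\otimes\rho\to\operatorname{Ind}_I^{I\cup\alpha}\sigma$. This contradicts our assumption.

**Step 2: every nonzero $X\subset\operatorname{Ind}_I\sigma$ contains some $\mathcal F_J(L_0,\pi_*)$ with $0\neq\pi_*\subset(\operatorname{Ind}_I^J\tau)^{\rm sm}$.** Take a composition series of $U(\mathfrak g)\otimes_{U(\mathfrak p_I)}\sigma_0'$ in $\mathcal O^{P_I}$. By (F1)–(F3), after enlarging $E$, it gives an increasing filtration of $(\operatorname{Ind}_I\sigma)^{\rm an}$ with quotients $\mathcal F_{J_i}(L_i,\pi_i)$, where $L_i$ is $J_i$-maximal. The first term is $\mathcal F_J(L_0,(\operatorname{Ind}_I^J\tau)^{\rm sm})$. For $i>0$, the highest weight of $L_i$ differs from $\lambda$.

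Let $i$ be the first step of the filtration that meets $X^{\rm an}$ nontrivially. By Proposition 5.1(c), $X^{\rm an}$ has a subrepresentation $Y\cong\mathcal F_{J_i}(L_i,\pi_*)$ with $0\neq\pi_*\subset\pi_i$.

Evaluation at $1$ maps $Y$ onto $\sigma$. So $Y'$ contains a highest weight vector of weight $\lambda$. This functional is nonzero on some $\mathcal F^{(n)}$, which by (5.1) is, as an $H_n$-representation, a finite sum of copies of $\mathcal F_{J_i}(L_i)$. By Proposition 5.1(a), $L_i$ has highest weight $\lambda$. Hence $i=0$.

**Step 3: conclusion.** Put $\Pi=\operatorname{Ind}_I^J\sigma$, so that $\operatorname{Ind}_I\sigma=\operatorname{Ind}_J\Pi$. The embedding of $\mathcal F_J(L_0,\pi_*)$ in $\operatorname{Ind}_J\Pi$ is induced by the surjection
$$W'\otimes\operatorname{Ind}_I^J\tau=\operatorname{Ind}_{P_I\cap M_J}^{M_J}(W'\otimes\tau)\longrightarrow\Pi.$$
By Step 1, $\pi_*$ is dense in $\operatorname{Ind}_I^J\tau$, so $W'\otimes\pi_*$ has dense image in $\Pi$. By (5.2) and Step 2, the closed subspace $X$ then contains every continuous compactly supported function $\bar N_J\to\Pi$. The $G$-translates of these functions span $\operatorname{Ind}_J\Pi$. Thus $X=\operatorname{Ind}_I\sigma$, which proves the first assertion of Theorem B.

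For the second assertion, return to the split group over the original field $F$. The pullback of $\operatorname{Ind}_\emptyset^\alpha\chi$ to $\mathrm{SL}_2(F)$ is the principal series of $\chi\circ\alpha^\vee$. Finite-dimensional continuous representations of $\mathrm{SL}_2(F)$ are direct sums of representations $\bigotimes_\iota\operatorname{Sym}^{n_\iota}$. The coinvariants of such a tensor product under the upper unipotent subgroup form the character $\prod_\iota\iota^{-n_\iota}$.

By Frobenius reciprocity, the space of $\mathrm{SL}_2(F)$-finite vectors in this principal series is therefore finite-dimensional, and it is nonzero exactly when (1.1) holds. This space is $M_\alpha$-stable, so the second assertion follows from the first. ∎
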